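\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tO}{\tilde{O}}

\title{Multicommodity Flows and Cuts in Directed Networks:\\ A Gap Below $n^{1/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the gap between multicommodity flows and cuts in directed
networks with arbitrary demands. For networks on $n$ nodes the best
upper bound known, due to Bodwin and Samborska \cite{BS}, is
$n^{1/3+o(1)}$. We show that $1/3$ is not the right exponent: the gap is
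$O(n^{0.32})$, both between maximum throughput flow and multicut and
between maximum concurrent flow and sparsest cut. The proof gives
randomized polynomial-time $O(n^{0.32})$-approximation algorithms for
the two cut problems. The results hold for polymatroidal capacities as
well, where Chekuri, Kannan, Raja and Viswanath \cite{CKRV} obtained a
bound of $\tO(n^{22/23})$.

Earlier rounding schemes cut one demand at a time and bound the number
of demands that can charge a node. These bounds are weakest for demands
that have few nodes at each distance from the source. We show that all
such demands can be cut together. To do so we order the nodes by their
number of ancestors and let a random multiplicative cascade on this
order decide how finely each interval is cut.
\end{abstract}

\section{Introduction}\label{sec:intro}
Let $G=(V,E)$ be a directed network on $n$ nodes whose capacity is shared
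by $k$ source-sink pairs $(s_1,t_1),\ldots,(s_k,t_k)$. A set of edges
that disconnects every pair is a {\em multicut}, and its capacity is an
upper bound on the total flow that the pairs can send. The largest
possible ratio between the minimum multicut and the maximum total flow
is the {\em flow-cut gap}. It measures how well cuts describe the
throughput of a network. It is also the integrality gap of the standard
relaxation for the NP-hard multicut problem, and the best approximation
algorithms known for that problem come from rounding this relaxation.

\medskip\noindent
{\bf Flow-cut gaps in directed networks:}
The work of Leighton and Rao \cite{LR} and its sequels
\cite{GVY,LLR,AR} determined the gap in undirected networks to be
$\Theta(\log k)$. In directed networks poly-logarithmic bounds hold if
the demands are symmetric \cite{KPRT} or the graph is planar
\cite{KS,CJ}. The general case is very different. Saks, Samorodnitsky and
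Zosin \cite{SSZ} showed that the gap can be $\Omega(k)$, and Chuzhoy and
Khanna \cite{CK} showed that it can be $\tilde\Omega(n^{1/7})$. The upper
bound went from $O(\sqrt{n\log n})$ (Cheriyan, Karloff and Rabani
\cite{CKR}) to $O(\sqrt n)$ (Gupta \cite{Gupta}) and then to
$\tO(n^{11/23})$ (Agarwal, Alon and Charikar \cite{AAC}). It stayed there
for almost twenty years, until Bodwin and Samborska \cite{BS} proved a
bound of $n^{1/3+o(1)}$. They derive it from a bound of $W^{1/2}n^{o(1)}$,
where $W$ is the sum of the lengths in the fractional solution.

The exponent $1/3$ is a natural place for this line of work to stop.
Gupta's analysis counts pairs of nodes that lie on a common flow path,
and that of \cite{BS} counts triangles formed by flow paths. There are
systems of $n$ paths of length $n^{1/3}$ on $n$ nodes with no repeated
pairs and no triangles (see \cite{BHT}), so one does not expect these
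counts alone to give more.

\medskip\noindent
{\bf Polymatroidal networks:}
In the model of Lawler and Martel \cite{LM} and Hassin \cite{Hassin}, the
edges that enter a node share a submodular capacity constraint, and so
do the edges that leave it. Edge capacities and node capacities are
special cases. Chekuri, Kannan, Raja and Viswanath \cite{CKRV} introduced
the multicommodity version of the model in order to study wireless
networks. They bounded its directed flow-cut gap by $\tO(n^{22/23})$
through a reduction to an edge-capacitated network with $O(n^2)$ nodes.
For integer capacities and flow value $\beta$ they also obtained a
multicut of cost $O(\beta^2)$. We state our results in this model, but
they are new already for edge capacities.

\subsection{Summary of results and main ideas}
The following bounds hold in every directed polymatroidal network on $n$
nodes, for any number of pairs.
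\begin{itemize}
\item The minimum multicut is at most $O(n^{0.32})$ times the maximum
  throughput flow. If the capacities are integers and the flow has value
  $\beta$, there is a multicut of cost $O(n^{\eps}\beta^{1.4705})$ for any
  fixed $\eps>0$ (Theorem~\ref{thm:multicut}).
\item The minimum sparsity of a cut is at most $O(n^{0.32})$ times the
  maximum concurrent flow (Theorem~\ref{thm:sparsest}).
\end{itemize}
The cuts can be found in randomized polynomial time.

We outline the proof, ignoring lower order factors. As in \cite{BS}, it
is enough to treat an unweighted graph on $N$ nodes in which we must
disconnect all pairs at distance more than $L$ by deleting nodes. The
fractional solution has value $W=N/L$, and we aim for a gap $g=W^\alpha$
with $\alpha<1/2$. Deleting a random distance layer around a source
removes each relevant node with probability $1/L$. We can therefore
afford to let each node be relevant to $g$ sources. By first cutting a
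sample of the sources, we arrange that for any node $u$ and any
descendant $x$ of $u$ there are few sources from which $x$ is much
farther than $u$. Then $u$ has at most $W/Y$ sources for which it has
more than $YL$ such far descendants, and these are affordable if
$g\ge W/Y$. The remaining sources may be numerous, and we have to deal
with them collectively.

Order the nodes by their number of ancestors and divide the order into
$M$ blocks. Two nodes that are joined by a path inside a block have
nearly the same ancestors. Hence a far descendant of $u$ tends to bring
along its own ancestors in the block as further far descendants of $u$.
A count shows that, for suitable $M$ and $w$ with $Mw=Y$, there are only
$w$ far descendants in each distance layer and each has only $wL/M$
ancestors inside its block. Cutting every block recursively at distance
$L/M$ now destroys all long paths from $u$, and contributes
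$Mw^\alpha\le Y$ to the gap. With $Y=\sqrt W$ this is a way of viewing the
bound of \cite{BS}; the count plays the role of their triangle argument.

This view shows that there is slack when $w$ is large. Our main new tool
creates slack when $w$ is small. In that case a long path has few
choices in each layer, so it should be possible to stop it by cutting a
few blocks finely and the others coarsely. Choosing the blocks
independently is not enough, because a demand may have detours around
obstacles of many different sizes. We choose them by a multiplicative
cascade, a construction that goes back to Mandelbrot (see \cite{KP}), and
prove in Section~\ref{sec:cascade} that no arrangement of detours with
small $w$ is likely to survive it. The contribution to the gap becomes
$M^{1-4\gamma/5}w^{\alpha+3\gamma}$ for any $\gamma\in[0,1/7]$. For the
right $\gamma$ this is $Y^\xi$ with $\xi<1$, and balancing it against
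$W/Y$ gives the improvement.

Charging to pairs of nodes is due to Gupta \cite{Gupta}. The parameter
$W$, the reduction to unweighted graphs, and the idea that cutting a
sample of the demands removes heavily shared pairs are from \cite{BS}.
Ancestor counts serve as a measure of progress in parallel reachability
algorithms \cite{Fineman,JLS}. We do not use any of these results as a
black box; the only results we quote are Theorems~\ref{thm:duality}
and~\ref{thm:kprt} below.

\section{Flows, Cuts and their Relaxations}\label{sec:prelim}
We follow the definitions of \cite{CKRV}. The sets of edges entering and
leaving a node $v$ are written $\delta^-(v)$ and $\delta^+(v)$. A
{\em directed polymatroidal network} comes with monotone submodular
functions $\rho_v^-$ and $\rho_v^+$ on the subsets of $\delta^-(v)$ and
$\delta^+(v)$. They vanish on the empty set and are given by value
oracles. A multicommodity flow is feasible if the total flow on every
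$S\subseteq\delta^\pm(v)$ is at most $\rho_v^\pm(S)$. Edge capacities $c$
correspond to $\rho_v^\pm(S)=\sum_{e\in S}c(e)$. The {\em maximum
throughput flow} is the largest total rate at which the pairs can send.
Given demands $D_1,\ldots,D_k$, the {\em maximum concurrent flow} is the
largest $\lambda$ for which all pairs can simultaneously send at rates
$\lambda D_i$. We assume that $s_i\ne t_i$ and that $s_i$ can reach $t_i$
for each $i$.

\medskip\noindent
{\bf Cuts:}
To pay for a set $F\subseteq E$, each of its edges is assigned to one of
its ends. If $F_v$ is the set assigned to $v$, then $v$ pays
$\rho_v^-(F_v\cap\delta^-(v))+\rho_v^+(F_v\cap\delta^+(v))$. The cost
$\nu(F)$ is the least total payment over all assignments. The set $F$
{\em separates} $(s,t)$ if it meets every path from $s$ to $t$, and it is
a {\em multicut} if it separates all the pairs. Its {\em sparsity} is
$\nu(F)/D(F)$, where $D(F)$ is the total demand of the pairs it
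separates.

\medskip\noindent
{\bf Relaxations:}
A {\em fractional cut} $\ell$ gives each edge $e=(u,v)$ two non-negative
numbers $\ell(e,u)$ and $\ell(e,v)$. Their sum is the length of $e$, and
$\dist_\ell$ is the resulting shortest path distance. Let
\[
h(\theta)=\sum_{v\in V}\Big(\rho_v^-\big(\{e\in\delta^-(v):\ell(e,v)\ge\theta\}\big)
+\rho_v^+\big(\{e\in\delta^+(v):\ell(e,v)\ge\theta\}\big)\Big).
\]
This function is non-increasing. The value of $\ell$ is
$\val(\ell)=\int_0^\infty h(\theta)\,d\theta$, which is the sum of the
Lov\'asz extensions of the capacity functions. Linear programming
duality takes the following form.

\begin{theorem}[{\cite[Section 3]{CKRV}}]\label{thm:duality}
The maximum throughput flow equals the minimum of $\val(\ell)$ subject to
$\dist_\ell(s_i,t_i)\ge1$ for all $i$. The maximum concurrent flow equals
the minimum of $\val(\ell)$ subject to $\sum_iD_i\,\dist_\ell(s_i,t_i)=1$.
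In both cases an optimal $\ell$ can be computed in polynomial time.
\end{theorem}

We also need the flow-cut gap for symmetric demands.

\begin{theorem}[Klein, Plotkin, Rao and Tardos \cite{KPRT}]\label{thm:kprt}
Let a directed graph have edge capacities $c(e)$ and edge lengths $x(e)$,
and let $k\ge2$ pairs be given with
$\dist_x(s_i,t_i)+\dist_x(t_i,s_i)\ge1$. One can find in polynomial time
a set of edges of capacity $O(\log^2k)\sum_ec(e)x(e)$ after whose removal
no pair lies in a single strongly connected component.
\end{theorem}

\section{Flow-Cut Gaps via an Unweighted Problem}\label{sec:gaps}
In this section we state our main technical theorem and derive the
flow-cut gaps from it. For nodes $u,v$ of a directed graph $H$, let
$d_H(u,v)$ be the least number of {\em nodes} on a path from $u$ to $v$;
thus $d_H(u,u)=1$. If there is such a path then $u$ is an {\em ancestor}
of $v$ and $v$ is a {\em descendant} of $u$. For a real $t>0$, a
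{\em $t$-cut} of $H$ is a set of nodes $X$ such that $d_H(u,v)\le t$
whenever $H-X$ has a path from $u$ to $v$. For $t<1$ the only $t$-cut is
the set of all nodes.

\begin{defn}
An exponent $\alpha\in(0,1]$ is {\em admissible} if for each $\eps>0$
there is a constant $C$ and a randomized polynomial-time algorithm with
the following guarantee. Given $t>0$ and a directed graph on $N$ nodes in
which each node has at most $Z$ ancestors, it always outputs a $t$-cut,
and the expected size of the output is at most
$CN^\eps\,(Z/t)^\alpha\,N/t$.
\end{defn}

If $t\ge Z$ the empty set is a $t$-cut. Hence only the case $Z/t>1$
matters, and an admissible exponent remains admissible when it is
increased. We prove the next theorem in Section~\ref{sec:uniform}.

\begin{theorem}\label{thm:uniform}
The exponent $0.4705$ is admissible.
\end{theorem}

\subsection{The reduction}
The reduction of \cite{CKRV} creates a node for each distinct length at
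each node of $G$. We first round the lengths to powers of two, which
keeps the number of new nodes at $O(n\log n)$. We then remove costs and
lengths by copying and subdividing nodes, in the spirit of \cite{BS}.

\begin{lemma}\label{lem:reduction}
Let $\alpha$ be admissible and fix $\eps>0$. For a fractional cut $\ell$
and $\Delta>0$ let
$\beta_\Delta=\frac1\Delta\int_{\Delta/(16n)}^{\Delta}h(\theta)\,d\theta$.
One can find in randomized polynomial time a set $F$ that separates all
pairs $(s,t)$ with $\dist_\ell(s,t)\ge\Delta$ and has
$\Ex\,\nu(F)=O(n^{\alpha/(1+\alpha)+\eps})\,\beta_\Delta$. If the capacity
functions are integer valued, one can instead ensure that
$\Ex\,\nu(F)=O(n^\eps)\,\beta_\Delta^{1+\alpha}$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the power of two in $[4n,8n)$. Let $\ell'(e,v)$ be the
largest element of $\{0,1/\Lambda,2/\Lambda,4/\Lambda,\ldots,1\}$ that is
at most $\ell(e,v)/\Delta$. Either $\ell'(e,v)=1$ or
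$\ell'(e,v)\ge\frac12(\ell(e,v)/\Delta-1/\Lambda)$. A simple path has
fewer than $2n$ edge ends, so $\dist_\ell(s,t)\ge\Delta$ implies
$\dist_{\ell'}(s,t)\ge1/4$.

A {\em port} is a triple $p=(v,\pm,\lambda)$ with $\lambda>0$ for which the
set $E_p=\{e\in\delta^\pm(v):\ell'(e,v)=\lambda\}$ is not empty. Its length
is $\lambda_p=\lambda$ and its cost is $c_p=\rho_v^\pm(E_p)$. There are
$O(n\log n)$ ports. Since $h$ is non-increasing,
\[
\sum_pc_p\lambda_p\le\sum_\lambda\lambda\,h(\lambda\Delta)
\le\sum_\lambda\frac2\Delta\int_{\lambda\Delta/2}^{\lambda\Delta}h(\theta)\,d\theta
\le2\beta_\Delta .
\]
To {\em cut} a port $p$ is to add $E_p$ to $F$. The capacity functions are
monotone and subadditive, so $\nu(F)$ is at most the total cost of the
ports that we cut.

Define a graph $G'$ whose nodes are $V$ and the ports. For each edge
$e=(u,v)$ it contains the path $u\to p\to p'\to v$, where
$p=(u,+,\ell'(e,u))$ and $p'=(v,-,\ell'(e,v))$; a triple of length zero is
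left out of the path. Give the nodes of $V$ length zero. Every walk in
$G'$ between nodes of $V$ is a concatenation of such paths, so distances
between nodes of $V$ in $G'$ are equal to $\dist_{\ell'}$.

Let $\tau=n^{-\alpha/(1+\alpha)}$. Cut all ports of cost zero and all ports
of length more than $\tau$, at a cost of at most $2\beta_\Delta/\tau$. If no
port remains we are done. Otherwise let $W=\sum\lambda_p$ and
$\beta'=\sum c_p\lambda_p\le2\beta_\Delta$, where the sums are over the
remaining ports. We build an unweighted graph $H$. For each remaining
port $p$ it has $\lceil c_pW/\beta'\rceil$ disjoint directed paths with
$\Lambda\lambda_p$ nodes each, which we call the copies of $p$. If $G'$ has
a path from $p$ to another remaining port $p'$ with all internal nodes
in $V$, we add an edge from the last node of every copy of $p$ to the
first node of every copy of $p'$. The graph $H$ has $N\le2\Lambda W$ nodes.
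Compute a $(\Lambda/8)$-cut $X$ of $H$ using $Z=N$, and cut every port all
of whose copies meet $X$.

Suppose that $\dist_\ell(s,t)\ge\Delta$ and that a simple path from $s$ to
$t$ avoids $F$. Its image in $G'$ visits at least one port, and each port
that it visits has a copy that avoids $X$. These copies form a path in
$H-X$, say from $a$ to $b$. Any path from $a$ to $b$ in $H$ consists of
whole copies. If it has $m$ nodes it yields a walk of length $m/\Lambda$
from $s$ to $t$ in $G'$. Hence $d_H(a,b)\ge\Lambda/4$, which contradicts
the choice of $X$.

The ports cut in the last step cost at most $(\beta'/W)|X|$. We have
$N=O(n^2\log n)$, so admissibility with parameter $\eps/5$ gives
$\Ex|X|=O(n^{\eps/2})W^{1+\alpha}$. The expected cost of this step is
therefore $O(n^{\eps/2})W^\alpha\beta_\Delta$. The first bound follows
because $W=O(\tau n\log n)$ and $(\tau n)^\alpha=1/\tau$. For the second
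bound take $\tau=1$. Then the initial step costs nothing, each remaining
port has $c_p\ge1$, and so $W\le\beta'\le2\beta_\Delta$.
\end{proof}

\subsection{Multicut}

\begin{theorem}\label{thm:multicut}
Let $\beta$ be the maximum throughput flow in a directed polymatroidal
network on $n$ nodes.
\begin{itemize}
\item Some multicut has cost $O(n^{0.32})\cdot\beta$.
\item If the capacity functions are integer valued then, for any fixed
  $\eps>0$, some multicut has cost $O(n^\eps)\cdot\beta^{1.4705}$.
\end{itemize}
Multicuts that meet these bounds in expectation can be found in
randomized polynomial time.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:reduction} with $\alpha=0.4705$ and $\Delta=1$ to an
optimal fractional cut from Theorem~\ref{thm:duality}. We have
$\beta_1\le\beta$ and $\alpha/(1+\alpha)<0.31996$.
\end{proof}

\subsection{Sparsest cut}
We pass to sparsest cut by grouping the demands by distance, as in
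\cite{AAC}.

\begin{theorem}\label{thm:sparsest}
Let $\beta$ be the maximum concurrent flow in a directed polymatroidal
network on $n$ nodes. Some cut has sparsity $O(n^{0.32})\cdot\beta$, and a
cut that meets this bound in expectation can be found in randomized
polynomial time.
\end{theorem}

\begin{proof}
Let $\ell$ be an optimal fractional cut. Consider the at most $k$ powers
of two $\Delta$ such that $\Delta\le\dist_\ell(s_i,t_i)<2\Delta$ for some
$i$. For each of them let $F_\Delta$ be the set given by
Lemma~\ref{lem:reduction}. Then
$\sum_\Delta\Delta\,D(F_\Delta)\ge\frac12\sum_iD_i\,\dist_\ell(s_i,t_i)=\frac12$.
Hence the sparsest of these sets has sparsity at most
$2\sum_\Delta\Delta\,\nu(F_\Delta)$. Each $\theta>0$ lies in $O(\log n)$ of the
intervals $[\Delta/(16n),\Delta]$, so
$\sum_\Delta\Delta\beta_\Delta=O(\log n)\beta$. The expected sparsity is thus
$O(n^{0.31997}\log n)\beta$.
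\end{proof}

\section{Monotone Routes under Random Budgets}\label{sec:cascade}
This section treats an abstract problem that does not refer to graphs.
In the application, the leaves of a tree will be consecutive parts of the
node order, the rows will be distance layers, and a long path will give
rise to a route.

Let $T$ be a finite rooted tree in which every internal node has a left
and a right child. Its leaves are ordered from left to right. We are
given an interval of integers, called {\em rows}, and a {\em mass}
$m_j(Q)\ge0$ for each row $j$ and leaf $Q$. For a node $v$ let $m_j(v)$ be
the sum of $m_j(Q)$ over the leaves $Q$ in the subtree of $v$. The
{\em resistance} at $v$ of a set $J$ of rows is
\[
\res_v(J)=\sum_{j\in J}m_j(v)^{-3},
\]
where $0^{-3}=\infty$.

Each node $v$ receives an independent {\em multiplier} $U_v$, which is
$1/128$ with probability $1/50$ and $1$ otherwise. Given $B>0$, the
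{\em budget} $B_v$ is $B$ times the product of the multipliers on the
path from the root to $v$, both ends included. We have
$\Ex\,U_v^{-1/7}=1.02$ and $\ln1.02<0.019803<(\ln2)/35$. Jensen's
inequality therefore gives
\begin{equation}\label{eq:moment}
\Ex\,U_v^{-\gamma}\le2^{\gamma/5}\qquad\text{for }0\le\gamma\le1/7 .
\end{equation}

\begin{defn}
Let $\sigma=0.0002$. A {\em route} for an interval $J$ of rows in a node
$v$ assigns to each $j\in J$ a leaf $Q_j$ in the subtree of $v$, such
that $Q_j$ is non-decreasing in $j$ and every leaf $Q$ satisfies
$\res_Q(\{j:Q_j=Q\})\le\sigma B_Q$.
\end{defn}

The next lemma is the main new ingredient of the paper. Its bound depends
neither on the size of the tree nor on how the mass of each row is
distributed among the leaves.

\begin{lemma}\label{lem:cascade}
For any fixed masses, the probability that $J$ has a route in the root is
at most $\exp(\sigma-\res_{\rm root}(J)/B)$.
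\end{lemma}

The idea is that an exponential tail bound is nearly preserved when two
subtrees are placed side by side. If the left subtree has mass only in
the early rows and the right one only in the late rows, then the
resistances add and the probabilities multiply. If some rows have mass
on both sides then a route has a choice, but those rows have a much
larger resistance in the children than in the parent. The following
inequality says that the net loss is at most a factor $e^{0.017}$, which
the multiplier at the parent will recover. Its proof is in
Appendix~\ref{app:two}.

\begin{lemma}\label{lem:two}
Let $a_j,a'_j\in(0,\infty]$ for $1\le j\le m$, and suppose that each
$c_j=(a_j^{-1/3}+{a'_j}^{-1/3})^{-3}$ is finite. Let
$A_i=\sum_{j\le i}a_j$ and $A'_i=\sum_{j>i}a'_j$. Then
\[
e^{-A'_0}+\sum_{i=1}^me^{-A_i}\big(e^{-A'_i}-e^{-A'_{i-1}}\big)
\le\exp\Big(0.017-\sum_{j=1}^mc_j\Big).
\]
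\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cascade}]
We prove the following for each node $v$ and each interval $J$, by
induction from the leaves. Condition on the multipliers strictly above
$v$, and let $b$ be the budget of the parent of $v$ (let $b=B$ if $v$ is
the root). Then
\begin{equation}\label{eq:induction}
\Pr[J\text{ has a route in }v]\le\exp(\sigma-\res_v(J)/b).
\end{equation}
If $\res_v(J)=\infty$ then some row of $J$ has no mass below $v$ and there
is no route. If $v$ is a leaf, a route can exist only when
$\res_v(J)\le\sigma B_v\le\sigma b$, and then the right hand side is at
least $1$.

Now let $v$ be internal, write $J=\{1,\ldots,m\}$, and condition on $U_v$
as well. Let $a_j$ and $a'_j$ be the resistances of row $j$ at the left
and right child, divided by $B_v$. In the notation of
Lemma~\ref{lem:two} we have $\sum_jc_j=\res_v(J)/B_v$. Let $I$ be the
largest $i\in\{0,\ldots,m\}$ such that $\{1,\ldots,i\}$ has a route in the
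left child. A route restricts to a route for any subinterval. Hence
$\Pr[I\ge i]\le e^{\sigma-A_i}$ by induction. For the same reason, if $J$
has a route in $v$ then $\{I+1,\ldots,m\}$ has a route in the right
child. The multipliers in the right subtree are independent of $I$, so
the probability of this event is at most
\[
\Ex\,e^{\sigma-A'_I}
=e^\sigma\Big(e^{-A'_0}+\sum_{i=1}^m\Pr[I\ge i]\big(e^{-A'_i}-e^{-A'_{i-1}}\big)\Big)
\le\exp(\kappa-\res_v(J)/B_v),
\]
where $\kappa=2\sigma+0.017=0.0174$. The last step uses
Lemma~\ref{lem:two}.

It remains to average over $U_v$. Let $x=\res_v(J)/b$. We may assume that
$x\ge\sigma$, since otherwise \eqref{eq:induction} is trivial. The
probability of a route is at most
$0.98\min\{1,e^{\kappa-x}\}+0.02\,e^{\kappa-128x}=e^{-x}f(x)$, where
\[
f(x)=0.98\min\{e^x,e^\kappa\}+0.02\,e^{\kappa-127x}.
\]
We need $f(x)\le e^\sigma$. The function $f$ is convex on $[\sigma,\kappa]$
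and decreasing on $[\kappa,\infty)$, so it suffices to check two points.
Since $128\sigma>\kappa$ we have $f(\sigma)\le e^\sigma$. Since
$127\kappa>\ln8$ we have
$f(\kappa)\le0.9825\,e^\kappa\le e^{\kappa-0.0175}<1$.
\end{proof}

\section{Cuts in Unweighted Directed Graphs}\label{sec:uniform}
We now turn to Theorem~\ref{thm:uniform}. We show that $1$ is admissible,
and that any admissible exponent above $0.4705$ can be lowered by a fixed
amount. In this section $\eps\in(0,1)$ is fixed, constants may depend on
$\eps$, and $\tO$ also hides factors $(\log N)^{O(1/\eps)}$.

\subsection{Potentials and sparse families}
A {\em potential} on $H$ is an integer valued function $\phi$ on the nodes
with $\phi(v)\le\phi(u)+1$ for each edge $(u,v)$. It satisfies
$\phi(v)-\phi(u)\le d_H(u,v)-1$, and it is also a potential on each
subgraph of $H$. For a positive integer $L$, a pair $(u,x)$ is
{\em $L$-long} for $\phi$ if $\phi(x)-\phi(u)\ge L$. Let $\Phi$ be a family
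of potentials. A node set $X$ {\em $L$-blocks} $\Phi$ if $H-X$ has no path
from $u$ to $x$ whenever $(u,x)$ is $L$-long for a member of $\Phi$. The
family is {\em $(L,K)$-sparse} in $H$ if each pair $(u,x)$ with $u$ an
ancestor of $x$ is $L$-long for at most $K$ members.

Our first lemma lets us restrict attention to sparse families.

\begin{lemma}\label{lem:sample}
Let $H$ have $N$ nodes, with $N$ sufficiently large in terms of $\eps$.
Let $K\ge N^\eps$, let $q=\lceil2/\eps\rceil$, and let $L_0,\ldots,L_{q-1}$
be positive integers. Given a family $\Phi$ of at most $N$ potentials, one
can find in polynomial time families
$\emptyset=\Phi_0\subseteq\cdots\subseteq\Phi_q=\Phi$ with the following
property. If $X$ $L_i$-blocks $\Phi_i$, then $\Phi_{i+1}$ is
$(L_i,K)$-sparse in $H-X$.
\end{lemma}

\begin{proof}
We obtain $\Phi_i$ from $\Phi_{i+1}$. For each pair of nodes consider the
set of members of $\Phi_{i+1}$ for which it is $L_i$-long. Let $\Phi_i$ be
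a greedy hitting set for those of these sets that have more than $K$
members. The stated property is immediate. If $|\Phi_{i+1}|\le K$ then
$\Phi_i$ is empty. Otherwise each greedy step hits at least a
$K/|\Phi_{i+1}|$ fraction of the remaining sets, so
$|\Phi_i|\le1+2|\Phi_{i+1}|(\ln N)/K<N^{-\eps/2}|\Phi_{i+1}|$. Hence $\Phi_0$
is empty.
\end{proof}

The second lemma is the usual rounding by distance layers. For a
positive integer $c$, call $(\phi,u)$ {\em $cL$-active} in $H$ if $u$ has a
descendant $x$ such that $(u,x)$ is $cL$-long for $\phi$.

\begin{lemma}\label{lem:layers}
If $A$ pairs $(\phi,u)$ with $\phi\in\Phi$ are $cL$-active in $H$, then one
can find in polynomial time a set of at most $A/L$ nodes that
$(c+1)L$-blocks $\Phi$.
\end{lemma}

\begin{proof}
Choose a residue $a$ modulo $L$ such that at most $A/L$ active pairs
$(\phi,v)$ have $\phi(v)\equiv a$, and delete the nodes $v$ of these pairs.
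Consider a path from $u$ to $x$ with $\phi(x)-\phi(u)\ge(c+1)L$. The
potential rises by at most one on each edge, so the path has a node $v$
with $\phi(u)\le\phi(v)<\phi(u)+L$ and $\phi(v)\equiv a$. The pair
$(\phi,v)$ is active, and so $v$ was deleted.
\end{proof}

\subsection{Blocking a sparse family}
The purpose of this subsection is to prove the following.

\begin{lemma}\label{lem:main}
Suppose that $\alpha\in[0.4705,1]$ is admissible. Let
$\xi=(15+4\alpha)/19$ and $r=\lceil1/\eps\rceil$. Let $N\ge2$ and
$1\le L\le Z\le N$, let $W=Z/L$, and let $K\ge N^\eps$ be a power of two
with $K\le2N^2$. Let $H$ have at most $N$ nodes, each with at most $Z$
ancestors, and let $\Phi$ be an $(L,K)$-sparse family of at most $N$
potentials. Then one can find in randomized polynomial time a set $X$
that $(5r+5)L$-blocks $\Phi$ and has
\[
\Ex|X|=\tO(N^\eps)\cdot\Big((W/K)^\alpha+K\,W^{\xi/(1+\xi)}\Big)\cdot\frac NL .
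\]
\end{lemma}

We delete four sets $X_1,\ldots,X_4$ in turn, and write $H_1,H_2,H_3$ for
the graphs that remain after the first three deletions. The first two
sets are preparatory. The third is chosen by the cascade, and the fourth
comes from Lemma~\ref{lem:layers}. Let $Y=W^{1/(1+\xi)}$, so that
$W/Y=Y^\xi=W^{\xi/(1+\xi)}$.

\paragraph{Preparing the graph:}
We choose $X_1$ of size $O(\log^2N)\,N/L$ so that $d_H(u,v)\le L$ for all
$u,v$ in the same strongly connected component of $H_1$. To find it,
replace each node $v$ by an edge $(v^{\rm in},v^{\rm out})$ of capacity $1$
and length $1/L$. Give the original edges length zero and a prohibitively
large capacity. Then apply Theorem~\ref{thm:kprt} to the pairs
$(u^{\rm in},v^{\rm out})$ with $d_H(u,v)>L$.

From now on $u\preceq x$ means that $u$ is an ancestor of $x$ in $H_1$,
and $z(x)\le Z$ is the number of such $u$. If $x'\preceq x$, then
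$z(x)-z(x')$ is the number of nodes $u$ with $u\preceq x$ and
$u\not\preceq x'$. In particular $z$ does not decrease along edges. Divide
the nodes of $H_1$ into $K$ {\em zones} according to the value of
$\lceil z(x)K/Z\rceil$.

\begin{prop}\label{prop:zones}
One can find $X_2$ with $\Ex|X_2|=O(N^\eps)(W/K)^\alpha N/L$ such that the
following holds. If a path of $H_2$ from $x$ to $y$ lies within one zone,
then $\phi(y)-\phi(x)\le2L$ for all $\phi\in\Phi$.
\end{prop}

\begin{proof}
Call a strongly connected component of $H_1$ large if it has more than
$Z/K$ nodes. An edge that enters a large component raises $z$ by more
than $Z/K$, and so it comes from a different zone. Let $S$ be the set of
nodes of a zone that are not in large components.

We claim that each $x\in S$ has at most $2Z/K$ ancestors in $H_1[S]$. Among
these ancestors choose $x'$ with $z(x')$ smallest. Those ancestors $y$ with
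$y\preceq x'$ have $z(y)=z(x')$, so they lie in the component of $x'$,
which is not large. The others number at most $z(x)-z(x')<Z/K$. This
proves the claim.

For each zone compute an $L$-cut of $H_1[S]$, and let $X_2$ be the union.
The size bound follows from admissibility. A path of $H_2$ within a zone
consists of a piece in one large component followed by a piece in $S$,
and either piece may be empty. A potential gains at most $L-1$ on each
piece and at most $1$ on the edge between them.
\end{proof}

\paragraph{The hierarchy:}
We define nested ordered partitions of the nodes of $H_2$, in which parts
are allowed to be empty. Let $\Gamma$ be the least power of two that
exceeds $\log_2N$. The only {\em class} of level $0$ is the whole node
set. For $i=1,\ldots,r$ we refine each class of level $i-1$ in two steps.
\begin{itemize}
\item Split the class into $K$ {\em blocks} of level $i$ according to the
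  value of $\lceil z(x)K^i/Z\rceil$, in increasing order.
\item For a node $x$ in such a block $R$, let $A_i(x)$ be its set of
  ancestors in $H_2[R]$. Split $R$ into $\Gamma$ classes of level $i$, with
  indices $a=0,\ldots,\Gamma-1$ in this order. The class of index $a$
  consists of the nodes with $2^a\le|A_i(x)|<2^{a+1}$.
\end{itemize}
There are $M_i=(K\Gamma)^i$ classes of level $i$. We identify them, in
lexicographic order, with the nodes at depth $\log_2M_i$ of a complete
binary tree $T$ with $M_r$ leaves. Each block lies within a zone. Along an
edge of $H_2$ the value of $z$ does not decrease, and neither does
$|A_i(\cdot)|$ if the edge is inside a block of level $i$. Therefore every
path of $H_2$ visits the leaves of $T$ in non-decreasing order.

\paragraph{The cascade cut:}
Draw multipliers and budgets on $T$ as in Section~\ref{sec:cascade}, with
\[
B=\frac{L}{3(rY)^3\ln N}.
\]
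Let $w_i=Y/K^{i-1}$. For a class $Q$ of level $i\ge1$ and index $a$ define
\[
s_Q=\frac L{M_i}+\frac{2^a}{w_i},\qquad
b_Q=\sigma B_QK^{3(i-1)},\qquad
t_Q=\max\{s_Q,b_Q\}.
\]
For every such class, use the admissibility of $\alpha$ to compute a
$t_Q$-cut of $H_2[Q]$. Let $X_3$ be the union of these cuts. Note that $X_3$
is chosen without reference to $\Phi$.

\begin{prop}\label{prop:cost}
$\Ex|X_3|=\tO(N^\eps)\,(KY)^\xi\,N/L$.
\end{prop}

\begin{proof}
Let $Q$ have level $i$ and index $a$. Each node of $H_2[Q]$ has at most
$2^{a+1}\le2w_it_Q$ ancestors. Given the multipliers, the cut for $Q$ thus
has expected size $O(N^\eps)\,w_i^\alpha|Q|/t_Q$. Let
$\gamma=5(1-\alpha)/19$; it lies in $[0,1/7]$. We have
\[
\frac1{t_Q}\le\Big(\frac{M_i}L\Big)^{1-\gamma}b_Q^{-\gamma}
\qquad\text{and}\qquad
b_Q=\frac{B_Q}B\cdot\frac{\sigma L}{3r^3w_i^3\ln N}.
\]
The ratio $B_Q/B$ is a product of $1+\log_2M_i$ independent multipliers, so
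\eqref{eq:moment} gives $\Ex(B_Q/B)^{-\gamma}\le(2M_i)^{\gamma/5}$. Hence the
expected size of the cut for $Q$ is
\[
\tO(N^\eps)\cdot M_i^{1-4\gamma/5}\,w_i^{\alpha+3\gamma}\cdot|Q|/L .
\]
By the choice of $\gamma$ both exponents are equal to $\xi$. Moreover
$M_iw_i=\Gamma^iKY=\tO(KY)$. The classes of one level are disjoint and there
are $r$ levels, so the claim follows by summation.
\end{proof}

\paragraph{Light and heavy pairs:}
It remains to show that few pairs $(\phi,u)$ are active in $H_3$. The
objects that we define next are used only in the analysis, and they do
not depend on the multipliers. All nodes mentioned are nodes of $H_2$.

Let $u\preceq x$. Every such pair $(u,x)$ is {\em $0$-bad}. For $i\ge1$ it is
{\em $i$-bad} if at most half of the nodes $x'\in A_i(x)$ satisfy
$u\preceq x'$.

\begin{prop}\label{prop:bad}
For $0\le i<r$ there are at most $2NZ/K^i$ pairs that are $i$-bad. No pair
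is $r$-bad.
\end{prop}

\begin{proof}
The case $i=0$ is clear. Let $i\ge1$ and fix $x$. For each $x'\in A_i(x)$,
the number of $u$ with $u\preceq x$ and $u\not\preceq x'$ is at most
$z(x)-z(x')<Z/K^i$. If $(u,x)$ is $i$-bad then $u$ is counted for at least
half of the nodes $x'$. Hence there are at most $2Z/K^i$ such $u$. For $i=r$
we have $Z/K^r\le1$, so all the counts are zero.
\end{proof}

For $\phi\in\Phi$ and a node $u$, let $D=D(\phi,u)$ be the set of nodes $x$
such that $u\preceq x$ and some path of $H_2$ within the zone of $x$ leads
from $x$ to a node $y$ with $\phi(y)\ge\phi(u)+3L$. The path may consist of
$x$ alone. This set has two properties.
\begin{itemize}
\item[(D1)] If $x\in D$ then $(u,x)$ is $L$-long for $\phi$. This follows from
  Proposition~\ref{prop:zones}.
\item[(D2)] If $x\in D$, $x'\in A_i(x)$ and $u\preceq x'$, then $x'\in D$. This
  holds because each block lies within a zone.
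\end{itemize}
Let $D_i$ be the set of $x\in D$ for which $(u,x)$ is $i$-bad. We call
$(\phi,u)$ {\em light} if $|D_i|\le LY/K^i$ for all $0\le i<r$, and
{\em heavy} otherwise.

\begin{prop}\label{prop:heavy}
There are at most $2rKN\,W/Y$ heavy pairs.
\end{prop}

\begin{proof}
By (D1) and sparsity, for each pair $(u,x)$ there are at most $K$
potentials $\phi$ with $x\in D(\phi,u)$. By Proposition~\ref{prop:bad}, the
sum of $|D_i|$ over all $(\phi,u)$ is therefore at most $2KNZ/K^i$. Hence at
most $2KNZ/(LY)$ pairs violate the condition for a given $i$.
\end{proof}

\begin{prop}\label{prop:light}
A light pair is $(5r+4)L$-active in $H_3$ with probability at most
$2N^{-3}$.
\end{prop}

\begin{proof}
Fix a light pair $(\phi,u)$. We first select classes that cover $D$ and
whose values $s_Q$ have a small sum. We then show that a long path from
$u$ yields a route through these classes.

Call a class of level $i\ge1$ and index $a$ {\em full} if its block $R$
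satisfies $|D\cap R|>2^{a-1}$. Suppose that such a class $Q$ is not full,
and let $x\in D\cap Q$. By (D2), the nodes $x'\in A_i(x)$ with $u\preceq x'$
all lie in $D\cap R$. They thus number at most $2^{a-1}\le|A_i(x)|/2$, and
$(u,x)$ is $i$-bad. In other words,
\begin{equation}\label{eq:notfull}
D\cap Q\subseteq D_i\quad\text{for every class $Q$ of level $i$ that is not full.}
\end{equation}
We regard the class of level $0$ as not full, and then \eqref{eq:notfull}
holds for it too. A {\em stopping class} is a full class with no full
class above it in $T$. Since no pair is $r$-bad, \eqref{eq:notfull} shows
that each $x\in D$ lies in a stopping class. This class is unique and we
denote it by $Q(x)$.

If a block $R$ of level $i$ contains a stopping class of level $i$, then $R$
is part of a class of level $i-1$ that is not full. Hence
\begin{equation}\label{eq:stopping}
D\cap R\subseteq D_{i-1}.
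\end{equation}
The full classes of level $i$ in $R$ have distinct indices $a$ with
$2^a<2|D\cap R|$, so their values $2^a$ add up to at most $4|D\cap R|$.
Summing over the blocks, the values $2^a$ of all stopping classes of level
$i$ add up to at most $4|D_{i-1}|\le4Lw_i$. There are at most $M_i$ such
classes. It follows that
\begin{equation}\label{eq:shear}
\sum_{Q\text{ stopping}}s_Q\le5rL .
\end{equation}

The stopping classes are ordered from left to right in $T$. For $x\in D$
let
\[
\psi(x)=\phi(x)-\phi(u)-\sum_{Q\text{ stopping},\;Q\le Q(x)}\lfloor s_Q\rfloor .
\]
We set up an instance of Lemma~\ref{lem:cascade}. The tree is $T$ with
everything below the stopping classes removed. The rows are
$J=\{3L,\ldots,4L-1\}$. A stopping class $Q$ of level $i$ has masses
\[
m_j(Q)=K^{i-1}\cdot|\{x\in D\cap Q:\psi(x)=j\}|,
\]
and all other leaves have mass zero. Neither the tree nor the masses
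depend on the multipliers. By \eqref{eq:stopping} and lightness, the total
mass is at most $\sum_{i=1}^rK^{i-1}|D_{i-1}|\le rLY$. By convexity,
$\res_{\rm root}(J)\ge L(rY)^{-3}=3B\ln N$. Lemma~\ref{lem:cascade} now shows
that $J$ has a route with probability at most $e^\sigma N^{-3}\le2N^{-3}$.

To finish, suppose that $H_3$ has a path from $u$ to a node whose potential
is at least $\phi(u)+(5r+4)L$. We construct a route. Let $y_0$ be the last
node of the path with $\phi(y_0)<\phi(u)+3L$, and let $y_1,\ldots,y_m$ be the
nodes that follow it. The nodes $y_1,\ldots,y_m$ all lie in $D$, and
$Q(y_1)\le\cdots\le Q(y_m)$. Put $\psi_0=\phi(y_0)-\phi(u)$ and
$\psi_p=\psi(y_p)$ for $p\ge1$. These are integers with $\psi_0<3L$ and
$\psi_p\le\psi_{p-1}+1$, and $\psi_m\ge4L$ by \eqref{eq:shear}. For $j\in J$
let $p(j)$ be the first index with $\psi_{p(j)}\ge j$. Then $p(j)\ge1$ and
$\psi_{p(j)}=j$. Let $Q_j=Q(y_{p(j)})$. This sequence is non-decreasing.

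Suppose that a stopping class $Q$ of level $i$ receives the rows
$j,\ldots,j'$. Let $y_p$ be the first of $y_1,\ldots,y_m$ that lies in $Q$.
Since $p\le p(j)$ we have $\psi_{p-1}\le j-1$. The subpath from $y_p$ to
$y_{p(j')}$ lies in $H_2[Q]$ and avoids the $t_Q$-cut of this graph. Counting
the edge into $y_p$ as well, we get
$\phi(y_{p(j')})-\phi(y_{p-1})\le\lfloor t_Q\rfloor$. Between the indices $p-1$
and $p(j')$, the sum subtracted in the definition of $\psi$ grows by at least
$\lfloor s_Q\rfloor$. Therefore
\[
j'-j+1\le\psi_{p(j')}-\psi_{p-1}\le\lfloor t_Q\rfloor-\lfloor s_Q\rfloor\le b_Q .
\]
Each of these rows has mass at least $K^{i-1}$ at $Q$. Their resistance at
$Q$ is thus at most $b_QK^{-3(i-1)}=\sigma B_Q$, as a route requires.
\end{proof}

We can now complete the proof of Lemma~\ref{lem:main}. There are at most
$N^2$ pairs $(\phi,u)$. By Propositions~\ref{prop:heavy}
and~\ref{prop:light}, the expected number that are $(5r+4)L$-active in
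$H_3$ is at most $2rKN\,W/Y+1$. Lemma~\ref{lem:layers} gives a set $X_4$ that
$(5r+5)L$-blocks $\Phi$ in $H_3$ and has expected size $O(KW/Y)\,N/L$. Let
$X=X_1\cup X_2\cup X_3\cup X_4$. Adding the four bounds, and using $\xi\le1$
and the choice of $Y$, proves the lemma.

\subsection{Proof of Theorem~\ref{thm:uniform}}
We first explain how a routine for sparse families gives a $t$-cut.
Suppose that, for some integer constant $c$, the routine $cL$-blocks any
$(L,K)$-sparse family, where $K\ge N^\eps$. Let $H$ have $N$ nodes, each with
at most $Z$ ancestors. We may assume that $t<Z\le N$. Let
$q=\lceil2/\eps\rceil$. If $t<c^q$, or if $N$ is too small for
Lemma~\ref{lem:sample}, then $t$ is bounded by a constant and we can afford
to delete all the nodes. Otherwise let $L_i=c^i\lfloor t/c^q\rfloor$ for
$0\le i\le q$. Then $L_i=\Theta(t)$ and $L_q\le\lfloor t\rfloor$.

For each node $s$, the function $\phi_s(v)=\min\{d_H(s,v),N\}$ is a
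potential. Apply Lemma~\ref{lem:sample} to the family $\Phi$ of these
potentials. The empty set $L_0$-blocks $\Phi_0$. If $X$ $L_i$-blocks $\Phi_i$,
then $\Phi_{i+1}$ is $(L_i,K)$-sparse in $H-X$, and one call to the routine
extends $X$ to a set that $L_{i+1}$-blocks $\Phi_{i+1}$. After $q$ calls we
have a set that $L_q$-blocks $\Phi$. It is a $t$-cut, because
$t<d_H(s,v)<\infty$ implies $\phi_s(v)-\phi_s(s)\ge\lfloor t\rfloor$.

\paragraph{The exponent 1 is admissible:}
Take $K=N^\eps$ and consider an $(L,K)$-sparse family. If $(\phi,u)$ is
$2L$-active, then $u$ has at least $L$ descendants $x$ such that $(u,x)$ is
$L$-long for $\phi$. At most $NZ$ pairs of nodes are joined by a path, so
there are at most $KNZ/L$ active pairs. Lemma~\ref{lem:layers} gives a
routine with $c=3$ that deletes at most $N^\eps(Z/L)\,N/L$ nodes.

\paragraph{Lowering the exponent:}
Let $\alpha\in[0.4705,1]$ be admissible, and let $\eta=10^{-6}$. Let $K$ be
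the least power of two that is at least $N^\eps(Z/t)^\eta$. With
Lemma~\ref{lem:main} as the routine, we obtain a $t$-cut of expected size
\[
\tO(N^{2\eps})\cdot\Big((Z/t)^{\alpha-\alpha\eta}+(Z/t)^{\eta+\xi/(1+\xi)}\Big)\cdot\frac Nt .
\]
Now
\[
\alpha-\frac\xi{1+\xi}=\alpha-\frac{15+4\alpha}{34+4\alpha}.
\]
This expression is increasing in $\alpha$, and at $\alpha=0.4705$ it equals
$0.000481/35.882>10^{-5}$. Both exponents of $Z/t$ are therefore at most
$\alpha-4\cdot10^{-7}$. As $\eps$ was arbitrary, $\alpha-4\cdot10^{-7}$ is
admissible. The new algorithm runs in polynomial time, since it does
polynomial work and makes polynomially many calls to the algorithm for
$\alpha$. Starting from $\alpha=1$, a fixed number of such steps brings the
exponent to $0.4705$ or below. Theorem~\ref{thm:uniform} follows.

\begin{remark}
The recursion has constant depth, but the depth and the constants hidden
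in our bounds are very large. We have made no attempt to reduce them.
\end{remark}

\section{Conclusions}
We showed that the flow-cut gap in directed networks is $O(n^{0.32})$ for
edge, node and polymatroidal capacities, and obtained the same
approximation ratio for multicut and sparsest cut. In particular, neither
of the exponents in the bounds $n^{1/3+o(1)}$ and $W^{1/2}n^{o(1)}$ is
tight. We have not determined the true exponent, and our bound is still
far from the lower bound of \cite{CK}.

We see no reason to believe that $0.32$ is the limit of the method. It
results from the power $3$ in the definition of resistance and the rate
$1/5$ in \eqref{eq:moment}. A version of Lemma~\ref{lem:cascade} with a
better trade-off between the two would lower the exponent with only
numerical changes to Section~\ref{sec:uniform}. Finding the best trade-off
is a one-dimensional question, and it seems a natural next step.

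\appendix
\section{Proof of Lemma~\ref{lem:two}}\label{app:two}
By continuity we may assume that all $a_j$ and $a'_j$ are finite. We pass
to continuous time. Let $C=\sum_jc_j$, and divide $[0,C]$ into consecutive
intervals of lengths $c_1,\ldots,c_m$. On the $j$'th interval let
$\lambda(\tau)=a_j/c_j$ and $\mu(\tau)=a'_j/c_j$. Then
$\lambda^{-1/3}+\mu^{-1/3}=1$ everywhere. Writing $p=\lambda^{-1/3}$, the
convexity of $x\mapsto x^4$ gives, for every $s\in[0,1]$,
\begin{equation}\label{eq:convex}
s^4\lambda+(1-s)^4\mu=p\Big(\frac sp\Big)^4+(1-p)\Big(\frac{1-s}{1-p}\Big)^4\ge1 .
\end{equation}

Let $P(\tau)=\exp(-\int_0^\tau\lambda)$, and let $S$ be the solution of
$S'=-\mu(S-P)$ with $S(0)=1$. Explicitly,
\[
S(C)=\exp\Big(-\int_0^C\mu\Big)+\int_0^CP(\tau)\,\mu(\tau)\exp\Big(-\int_\tau^C\mu\Big)d\tau .
\]
On the $i$'th interval we have $P(\tau)\ge e^{-A_i}$, and the integral of
$\mu(\tau)\exp(-\int_\tau^C\mu)$ over this interval is
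$e^{-A'_i}-e^{-A'_{i-1}}$. Hence the left hand side in the lemma is at most
$S(C)$, and it suffices to show that $\ln S(C)\le0.017-C$.

Since $(S-P)'=\lambda P-\mu(S-P)$ and $S(0)=P(0)$, we have $S\ge P>0$
throughout. Let $y=1-P/S\in[0,1)$ and $v=\ln(S/P)=-\ln(1-y)$. Then $v(0)=0$
and, except at the ends of the intervals,
\[
(\ln S)'=-\mu y,\qquad v'=\lambda-\mu y .
\]
The function
\[
s\mapsto\frac{(1-s)^3}{(1+s)(1+s^2)}
\]
is a continuous decreasing bijection from $(0,1]$ to $[0,1)$. Let $s=s(v)$
be the point that it maps to $y=1-e^{-v}$, so that $(1-s)^4=(1-s^4)y$. For
this $s$, inequality \eqref{eq:convex} reads $s^4v'+\mu y\ge1$. Thus
$(\ln S)'\le-1+s(v)^4v'$, and integration gives
\[
\ln S(C)+C\le\int_0^{v(C)}s(v)^4\,dv\le\int_0^\infty s(v)^4\,dv=\int_0^14s^3\,v(s)\,ds,
\]
where $v(s)$ is the inverse of $s(v)$ and the last step is Fubini's
theorem.

It remains to estimate this integral. Let $x=s(1-s)/2\le1/8$. The identity
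$1-s^4-(1-s)^4=4s(1-s)(1-x)$ gives
\[
v(s)=\ln(1-s^4)-\ln4-\ln s-\ln(1-s)-\ln(1-x).
\]
Against the weight $4s^3$ on $[0,1]$, the functions $\ln(1-s^4)$, $\ln s$ and
$\ln(1-s)$ have integrals $-1$, $-1/4$ and $-25/12$. For $0\le x\le1/8$ we
have $-\ln(1-x)\le x+x^2/2+8x^3/21$, and these three terms have integrals
$1/15$, $1/336$ and $1/4410$ against the same weight. Therefore
\[
\int_0^14s^3\,v(s)\,ds\le\frac43-\ln4+\frac1{15}+\frac1{336}+\frac1{4410}
<0.01691<0.017 .
\]
This proves the lemma. \qed

\begin{thebibliography}{99}

\bibitem{AAC} A.~Agarwal, N.~Alon and M.~Charikar.
Improved approximation for directed cut problems.
In {\em Proc.\ STOC}, 671--680, 2007.

\bibitem{AR} Y.~Aumann and Y.~Rabani.
An $O(\log k)$ approximate min-cut max-flow theorem and approximation algorithm.
{\em SIAM J.\ Comput.} 27(1), 1998.

\bibitem{BHT} G.~Bodwin, G.~Hoppenworth and O.~Trabelsi.
Bridge girth: a unifying notion in network design.
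In {\em Proc.\ FOCS}, 2023. arXiv:2212.11944.

\bibitem{BS} G.~Bodwin and L.~Samborska.
Improved upper bounds for the directed flow-cut gap.
arXiv:2604.03412, 2026.

\bibitem{CJ} C.~Chekuri and R.~Jain.
Node-weighted multicut in planar digraphs.
arXiv:2601.20038, 2026.

\bibitem{CKRV} C.~Chekuri, S.~Kannan, A.~Raja and P.~Viswanath.
Multicommodity flows and cuts in polymatroidal networks.
In {\em Proc.\ ITCS}, 2012. arXiv:1110.6832.

\bibitem{CKR} J.~Cheriyan, H.~Karloff and Y.~Rabani.
Approximating directed multicuts.
{\em Combinatorica} 25(3):251--269, 2005.

\bibitem{CK} J.~Chuzhoy and S.~Khanna.
Polynomial flow-cut gaps and hardness of directed cut problems.
{\em J.\ ACM} 56(2), 2009.

\bibitem{Fineman} J.~Fineman.
Nearly work-efficient parallel algorithm for digraph reachability.
In {\em Proc.\ STOC}, 2018.

\bibitem{GVY} N.~Garg, V.~Vazirani and M.~Yannakakis.
Approximate max-flow min-(multi)cut theorems and their applications.
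{\em SIAM J.\ Comput.} 25(2), 1996.

\bibitem{Gupta} A.~Gupta.
Improved results for directed multicut.
In {\em Proc.\ SODA}, 2003.

\bibitem{Hassin} R.~Hassin.
{\em On Network Flows}. PhD thesis, Yale University, 1978.

\bibitem{JLS} A.~Jambulapati, Y.~P.~Liu and A.~Sidford.
Parallel reachability in almost linear work and square root depth.
In {\em Proc.\ FOCS}, 2019.

\bibitem{KP} J.-P.~Kahane and J.~Peyri\`ere.
Sur certaines martingales de Benoit Mandelbrot.
{\em Advances in Math.} 22, 1976.

\bibitem{KS} K.~Kawarabayashi and A.~Sidiropoulos.
Embeddings of planar quasimetrics into directed $\ell_1$ and polylogarithmic
approximation for directed sparsest-cut.
In {\em Proc.\ FOCS}, 2021. arXiv:2111.07974.

\bibitem{KPRT} P.~Klein, S.~Plotkin, S.~Rao and \'E.~Tardos.
Approximation algorithms for Steiner and directed multicuts.
{\em J.\ Algorithms} 22(2), 1997.

\bibitem{LM} E.~Lawler and C.~Martel.
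Computing maximal ``polymatroidal'' network flows.
{\em Math.\ Oper.\ Res.} 7(3), 1982.

\bibitem{LR} T.~Leighton and S.~Rao.
Multicommodity max-flow min-cut theorems and their use in designing
approximation algorithms.
{\em J.\ ACM} 46(6), 1999.

\bibitem{LLR} N.~Linial, E.~London and Y.~Rabinovich.
The geometry of graphs and some of its algorithmic applications.
{\em Combinatorica} 15(2), 1995.

\bibitem{SSZ} M.~Saks, A.~Samorodnitsky and L.~Zosin.
A lower bound on the integrality gap for minimum multicut in directed networks.
{\em Combinatorica} 24(3), 2004.

\end{thebibliography}
\end{document}
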